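# The Eisenstein cohomology of GLₙ(ℤ) and SLₙ(ℤ) for every n and every highest weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bajpai, Harder, Horozov and Moya Giusti computed the Eisenstein cohomology of $SL_3(\mathbb Z)$ for every highest weight in terms of cusp forms. We do this for every $n$. Each cuspidal support contributes the cohomology of an explicit finite complex. At level one, the only analytic input to its differential is whether certain central Rankin–Selberg values vanish. We also treat all congruence levels, and prove the Ash–Gunnells–McConnell conjecture on Eisenstein classes for $\Gamma_0(p)\subset SL_4(\mathbb Z)$.

## 1. Introduction

### 1.1. Previous results

As in [BHHM], the Eisenstein cohomology $H^*_{\rm Eis}=H^*/H^*_!$ is the image of restriction to the Borel–Serre boundary.

* For $n=3$, it is computed for all highest weights in [BHHM], continuing Harder [Ha].
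* For $n=4$, Horozov [Ho1, Ho2] computes it for symmetric powers and their determinant twists, and for further weights assuming conjectures. Bajpai and Deng [BD] compute all Euler characteristics.
* For general $n$, Franke's spectral sequence converges to the cohomology and degenerates for regular weights [F1, Theorem 19]. For trivial coefficients, Franke [F2] computed the summand with the Hecke eigenvalues of the constant function. Harder and Raghuram [HR] relate the contributions of maximal parabolic subgroups to critical $L$-values. Deng [D] proves the Church–Farb–Putman vanishing conjecture by bounding the degrees in which each cuspidal support contributes.

We compute every summand, in every degree, for every weight. As in [BHHM], the cusp forms themselves are inputs. Our complex generalizes Franke's complex of compact duals [F2], which is the case of a single chain of characters below.

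### 1.2. Notation

Write $\nu=|\det|$, and $\times$ for normalized parabolic induction. Let $V$ be the irreducible algebraic representation of $GL_n(\mathbb C)$ whose dual has highest weight $\lambda$. Put $\ell_i=\lambda_i+\frac{n+1}2-i$, $K=O(n)$, and
$$H^*(V)=\varinjlim_{K_f}H^*\big(GL_n(\mathbb Q)\backslash GL_n(\mathbb A)/K\mathbb R_{>0}K_f,\ V\big).$$
The $GL_n(\hat{\mathbb Z})$-invariants are $H^*(GL_n(\mathbb Z),V)$. Also
$$H^*(SL_n(\mathbb Z),V)=H^*(GL_n(\mathbb Z),V)\oplus H^*(GL_n(\mathbb Z),V\otimes\det),$$
and likewise for $H_!$.

**Supports.** Write a cuspidal representation of $GL_d(\mathbb A)$ as $\sigma=\sigma^u\nu^{e(\sigma)}$, with $\sigma^u$ unitary and $e(\sigma)$ real. Its degree is $d_\sigma=d$. Its infinitesimal character $\Lambda_\sigma$ is a multiset of $d$ numbers.

A *support* is a collection $\Sigma$ of cuspidal representations with $\bigsqcup\Lambda_\sigma=\{\ell_1,\dots,\ell_n\}$. Its members are distinct. By [F1, FS], $H^*(V)=\bigoplus_\Sigma H^*(V)_\Sigma$.

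**Blocks.** A *link* is a pair $(\sigma,\sigma\nu^{-1})$ of members of $\Sigma$. Let $\mathcal L$ be the set of links. A subset $J\subset\mathcal L$ partitions $\Sigma$ into connected components, its *blocks*. Each block is a segment $\{\sigma,\sigma\nu^{-1},\dots,\sigma\nu^{1-b}\}$. The blocks of $\mathcal L$ itself are called *chains*.

For a block $B$, let $e(B)$ be its mean exponent and $\Pi_B$ the essentially discrete automorphic representation attached to it [MW1]. Order the blocks of $J$ by decreasing $e(B)$, breaking ties by a fixed numbering of the chains. For $J=\emptyset$ this orders $\Sigma$. Put
$$q_\Sigma=\sum_\sigma\Big(\Big\lfloor \frac{(d_\sigma+1)^2}4\Big\rfloor-1\Big)+\sum_{\sigma\text{ before }\tau}\#\{(a,b)\in\Lambda_\sigma\times\Lambda_\tau:a>b\}.$$

**Signs.** Let $\Delta$ be a chain whose members have degree $d$. Put $\varepsilon_\Delta=+$ if $d$ is even. If $d$ is odd, put
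$$\varepsilon_\Delta=\omega_{\sigma_\infty}(-1)\,(-1)^{e(\sigma)+(n-d)/2+p(\sigma)}.$$
Here $\omega$ is the central character, and $p(\sigma)$ counts the $\tau\in\Sigma$ of odd degree with $e(\tau)>e(\sigma)$. By Lemma 4, the choice of $\sigma\in\Delta$ does not matter.

**Exterior algebras.** For a chain of degree $d$, let $\Omega_b^+$ be the exterior algebra with $g_i$ generators of degree $2i-1$ for $1\le i\le b$, where
$$g_1=\lceil d/2\rceil-1,\qquad g_i=\lfloor d/2\rfloor\ \ (i\text{ even}),\qquad g_i=\lceil d/2\rceil\ \ (i>1\text{ odd}).$$
For even $b$, let $\Omega_b^-={\rm pf}_b\,\Omega_b^+$ be the free module on a symbol ${\rm pf}_b$ of degree $b$. For odd $b$, let $\Omega_b^-=0$. Define ${\rm res}:\Omega^\pm_{a+b}\to\Omega^\pm_a\otimes\Omega^\pm_b$ multiplicatively by
$$\beta\mapsto\beta\otimes1+1\otimes\beta,\qquad {\rm pf}_{a+b}\mapsto{\rm pf}_a\otimes{\rm pf}_b ,$$
where $\beta$ is a generator and absent symbols are zero.

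Let $\Omega_J=\bigotimes_B\Omega^\varepsilon_{|B|}$, where each block has the degree and sign of its chain. For $J\subset J'$ we obtain transposed maps ${\rm res}^\vee:\Omega_J^\vee\to\Omega_{J'}^\vee$.

### 1.3. New results

Let $\mathcal I_J$ be the finite part of $\times_B\Pi_B$. Residues of Eisenstein series give a commutative cube of maps $r_{J,J'}:\mathcal I_J\to\mathcal I_{J'}$, defined in §4.

**Theorem A (all levels).** *As a $GL_n(\mathbb A_f)$-module, $H^*(V)_\Sigma$ is the cohomology of the complex*
$$\bigoplus_{J\subset\mathcal L}\mathcal I_J\otimes\Omega_J^\vee,\qquad \partial=\sum_{\alpha\notin J}\pm\, r_{J,J\cup\alpha}\otimes{\rm res}^\vee .$$
*The signs are the usual ones for a cube. The dual of the degree $j$ part of $\Omega_J$ is placed in degree $q_\Sigma+|J|-j$.*

For blocks $A,B$, let $h(A,B)$ count the pairs $(\sigma,\tau)\in A\times B$ with
$$|e(\sigma)-e(\tau)|=\tfrac12\quad\text{and}\quad L(\tfrac12,\sigma^u\times\tilde\tau^u)=0 .$$
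Put $v(J)=\sum\lfloor h(A,B)/2\rfloor$, summed over unordered pairs of blocks of $J$.

**Theorem B (level one).** *The space $H^*(GL_n(\mathbb Z),V)_\Sigma$ is zero unless all members of $\Sigma$ are unramified at all primes. Suppose that they are.*

1. *It is the cohomology of $\bigoplus_J\Omega_J^\vee$, graded as above. The component $J\to J\cup\alpha$ of the differential is $\pm{\rm res}^\vee$ if $v(J)=v(J\cup\alpha)$, and zero otherwise.*
2. *If $v$ is identically zero, its Poincaré polynomial is $t^{q_\Sigma+|\Sigma|}\prod_\Delta Q_\Delta(1/t)$. Here $Q_\Delta(u)$ is the coefficient of $\xi^{|\Delta|}$ in*
$$\frac{1+uy}{1+u-u(1-y)W},\qquad W=1+\sum_{b\ge1,\ j\ge0}\dim(\Omega_b^{\varepsilon_\Delta})^j\,\xi^bu^j,$$
*with $y=\xi$ if $\varepsilon_\Delta=+$, and $y=u^2\xi^2$ if $\varepsilon_\Delta=-$.*

Harder remarked that orders of vanishing might play a role in higher rank ([Ha], quoted in [BHHM]). For the Betti numbers of $GL_n(\mathbb Z)$ they never do.

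It remains to remove $H_!$. Let $\Sigma$ be a single chain of length $m$, degree $d$ and sign $\varepsilon$. Put $\varepsilon'=(-1)^{d(m-1)}\varepsilon$. Every monomial of $\Omega_m^\varepsilon$ has a *complement* in $\Omega_m^{\varepsilon'}$, formed from the remaining generators.

Let $U^\pm\subset\Omega_m^\pm$ be the common kernel of the maps to $\Omega_a^\pm\otimes\Omega^\pm_{m-a}$ for $0<a<m$. It is spanned by monomials:

* For $m\ge2$, $U^+$ is spanned by those containing a generator of degree $2m-1$.
* For $m\ge4$, $U^-$ is spanned by those containing a generator of degree $2m-3$ or $2m-1$.
* In the remaining cases, $U^\pm=\Omega_m^\pm$.

**Theorem C (interior cohomology).** *The space $H^*_!(V)_\Sigma$ is zero unless $\Sigma$ is a single chain. For a single chain, $H^q_!(V)_\Sigma$ is a sum of copies of $\Pi_{\Sigma,f}$. There is one copy for each monomial of degree $q_\Sigma+m-1-q$ in $U^\varepsilon$ whose complement lies in $U^{\varepsilon'}$. In particular, $H_!=H_{\rm cusp}$ if $n\le5$ or $n$ is prime.*

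Theorems B and C determine the Eisenstein cohomology of $GL_n(\mathbb Z)$ and $SL_n(\mathbb Z)$ for all $n$ and $V$. For $n=3$ they give the nine cases of the main theorem of [BHHM]. In §6 we write out $n=4$ and prove the conjecture of [AGM].

**Convention.** Positive real scalars act by a fixed character on all our modules. We therefore replace subgroups of $GL_n(\mathbb R)$ by their parts with $|\det|=1$. Their complexified Lie algebras are denoted by gothic letters, so $\mathfrak g=\mathfrak{sl}_n$.

## 2. A resolution of the space of automorphic forms

Fix $\Sigma$. Let $\mathfrak a=\{z\in\mathbb C^\Sigma:\sum d_\sigma z_\sigma=0\}$, of dimension $r=|\Sigma|-1$. For a link $\alpha=(\sigma,\tau)$ put $x_\alpha=z_\sigma-z_\tau$. Complete these to linear coordinates $(x_i)$ on $\mathfrak a$.

Let $\mathfrak a_J$ be the subspace where $x_\alpha=0$ for all $\alpha\in J$. Let $R_J$ be its ring of holomorphic germs at $0$, and $R=R_\emptyset$. For $z\in\mathfrak a_J$ put $I_J(z)=\times_B\Pi_B\nu^{z_B}$.

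In the compact picture, let $I_J=R_J\otimes I_J(0)$ be the module of germs of holomorphic $K$-finite sections. Write $E_J(\phi)$ for the Eisenstein series of $\phi\in I_J$, and $M(u)$ for the intertwining operator of a permutation $u$ of the blocks.

We use the following results.

**(E1)** [MW1] The representation $\Pi_B$ is spanned by iterated residues of Eisenstein series on $\times_{\sigma\in B}\sigma$, taken in decreasing order, and is its Langlands quotient. Its only cuspidal constant term lists $B$ in increasing order. If $B$ is cut into segments $A,A'$ with $e(A)>e(A')$, the Eisenstein series on $\Pi_A\nu^z\times\Pi_{A'}$ has a simple pole at $z=0$, whose residues span $\Pi_B$.

**(E2)** [MW2, BL] Eisenstein series are meromorphic, with poles along hyperplanes. They satisfy the functional equations, induction in stages, and the constant term formula.

**(E3)** [F1, Theorems 14 and 18; FS] We have $H^*(V)_\Sigma=H^*(\mathfrak g,K;\mathcal A_\Sigma\otimes V)$, where $\mathcal A_\Sigma$ is the space of automorphic forms with cuspidal support $\Sigma$. This space is spanned by the main values at $0$ of the $z$-derivatives of the $E_J(\phi)$, for all $J$ and all constant sections $\phi$. A main value is the constant Laurent coefficient along a fixed generic line.

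In (E3) we have used [MW1]: the inducing data in Franke's filtration are the partitions of $\Sigma$ into segments, in dominant order.

Let $w_J$ be the ordering of $\Sigma$ that lists the blocks of $J$ in their order, and lists each block increasingly. Let ${\rm ct}_J$ be the component of the cuspidal constant term belonging to $w_J$. Different orderings give different components, because the members of $\Sigma$ are distinct.

By (E1), the cuspidal constant terms of $E_J$ involve only orderings in which every link of $J$ is increasing. The increasing links of $w_{J'}$ are exactly those of $J'$. Hence:

* **(a)** ${\rm ct}_{J'}E_J=0$ unless $J\subset J'$.
* **(b)** If $J\subset J'$, then $w_{J'}$ arises from $w_J$ by a permutation $u$ of the blocks of $J$. Thus ${\rm ct}_{J'}E_J(\phi)$ is the cuspidal constant term of $M(u)\phi$.
* **(c)** For constant $\phi$, we have ${\rm ct}_JE_J(\phi)=e^{\langle z,H\rangle}\phi_0$, where $H$ is the height function and $\phi\mapsto\phi_0$ is injective. As $\phi$ runs through a basis, the Taylor coefficients of these functions are linearly independent.

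**Lemma 1.** *If $f\in\mathcal A_\Sigma$ and all ${\rm ct}_Jf$ vanish, then $f=0$. If all ${\rm ct}_{J'}E_J(\phi)$ are holomorphic at $0$, then so is $E_J(\phi)$.*

*Proof.* Suppose $f\neq0$, and write it as a combination of main values as in (E3). Choose $J$ minimal among those occurring with a nonzero coefficient. By (a) and (c), ${\rm ct}_Jf\ne0$.

For the second claim, choose a product $p$ of linear forms, of least degree, such that $pE_J(\phi)$ is holomorphic. Suppose a linear form $l$ divides $p$. The Taylor coefficients of $(pE_J(\phi))|_{l=0}$ lie in $\mathcal A_\Sigma$ and are killed by every ${\rm ct}_{J'}$. They therefore vanish, which contradicts the minimality of $p$. ∎

**Proposition 2.** *The germ $\big(\prod_{\alpha\in\mathcal L\setminus J}x_\alpha\big)E_J(\phi)$ is holomorphic at $0$. There are equivariant $R$-linear maps $\rho_{J,J'}:I_J\to I_{J'}$, forming a commutative cube, such that*
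$${\rm Res}_{x_\alpha=0}E_J(\phi)=E_{J\cup\alpha}(\rho_{J,J\cup\alpha}\phi).$$

*Proof.* Consider blocks $A,B$ of $J$, with $A$ before $B$.

If $A\cup B$ is not a segment, it has no links other than those inside $A$ and $B$. Apply Lemma 1 to the support $A\cup B$ on the smaller general linear group, twisting by $\nu^{1/2}$ if necessary. By (a) and (c), its Eisenstein series is holomorphic at $0$. So is the operator exchanging $A$ and $B$, since it is a component of the constant term.

If $A\cup B$ is a segment, joined by the link $\alpha$, then (E1) shows that this operator has at most a simple pole along $x_\alpha=0$.

Every $M(u)$ is a product of such operators, with each pair of blocks occurring at most once. The first assertion follows from (b) and Lemma 1.

Now let $\alpha$ join $A$ to $B$. Let $u$ arrange the blocks in the order prescribed by $J\cup\alpha$, with $A$ immediately before $B$. It exchanges no two blocks of the same chain, so $M(u)$ is holomorphic. Define $\rho_{J,J\cup\alpha}$ as $M(u)$, followed by restriction to $x_\alpha=0$ and the map induced by the residue $\Pi_A\times\Pi_B\to\Pi_{A\cup B}$.

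The functional equation and induction in stages give the displayed identity. Residues along coordinate hyperplanes commute, and each $E_{J'}$ is injective. Hence the cube commutes. ∎

Let $I_\bullet$ be the total complex of this cube, with $I_J$ in degree $|J|$.

**Proposition 3.** *We have $H^q(V)_\Sigma\cong H^{q+r}\big({\rm Tot}\,C^*(\mathfrak g,K;I_\bullet\otimes V)\big)$.*

*Proof.* Let $\check C=\bigotimes_i(R\to R[x_i^{-1}])$, in degrees $0,\dots,r$, and let $T=\check C\otimes_RI_\bullet$.

The complex $\check C\otimes I_J$ has cohomology only in its top degree $r-|J|$. A basis consists of the products of basis vectors of $I_J(0)$ with monomials having negative exponent in every $x_i$, $i\notin J$. Consequently $T$ has cohomology only in its top degree $r$, and these elements, for all $J$, form a basis of $H^r(T)$.

Define an equivariant map
$$T^r=\bigoplus_JI_J[x_i^{-1}:i\notin J]\longrightarrow\mathcal A_\Sigma$$
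by sending $\phi$ to the coefficient of $\prod_{i\notin J}x_i^{-1}$ in $E_J(\phi)$. This makes sense by Proposition 2.

With suitable signs in the total complex, the image of $T^{r-1}$ is spanned by the elements $\phi-\rho_{J,J\cup i}\phi$. Here $i\notin J$, the section $\phi$ has no pole in $x_i$, and the second term is omitted if $i$ is not a link. Proposition 2 says that these elements map to zero.

The resulting map $H^r(T)\to\mathcal A_\Sigma$ is injective: apply (a) and (c) to a minimal $J$ occurring in an element of the kernel. Its image contains every Laurent coefficient of every $E_J(\phi)$, and hence all the main values in (E3). So it is an isomorphism.

Thus $H^q(V)_\Sigma=H^{q+r}(\check C\otimes_RN)$, where $N={\rm Tot}\,C^*(\mathfrak g,K;I_\bullet\otimes V)$. The cohomology of $N$ is killed by a power of the maximal ideal of $R$. This follows from Lemma 5 and Proposition 7, whose proofs do not use the present section. Hence $\check C\otimes_RN\to N$ is a quasi-isomorphism. ∎

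## 3. The real place

By Clozel's purity lemma [C, Lemme 4.9], each $\sigma_\infty^u$ is tempered. It is therefore a product of $\lfloor d_\sigma/2\rfloor$ distinct discrete series of $GL_2(\mathbb R)$ and at most one character. In particular $\Lambda_\sigma=e(\sigma)+S_\Delta$, where $S_\Delta=-S_\Delta$ depends only on the chain of $\sigma$.

Let $[\Delta]$ be the real interval spanned by the exponents in $\Delta$. Two chains *overlap* if their intervals meet.

**Lemma 4.** *If $\sigma,\tau$ lie in distinct overlapping chains, they are not both of odd degree, and $\sigma_\infty\nu^{z}\times\tau_\infty\nu^{z'}$ is irreducible for small $z,z'$. For small $z\in\mathfrak a$, the isomorphism class of*
$$\mathop{\times}_{B\text{ block of }J}\ \ \mathop{\times}_{\sigma\in B\text{ decreasing}}\sigma_\infty\nu^{z_\sigma}\tag{1}$$
*is independent of $J$.*

*Proof.* Call the chains $\Delta,\Delta'$, and take $a\in S_\Delta$, $a'\in S_{\Delta'}$. The intervals $[\Delta]+a$ and $[\Delta']+a'$ have endpoints in $\ell_1+\mathbb Z$. They share no point of this coset, because the $\ell_i$ are distinct. So they are disjoint.

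Since $[\Delta]$ meets $[\Delta']$, it follows that $a\ne a'$, and that the first interval lies to the right of the second exactly when $a>a'$. In particular, $S_\Delta$ and $S_{\Delta'}$ cannot both contain $0$. Also, for $a,a'\ge0$, the intervals with endpoints $e(\sigma)\pm a$ and $e(\tau)\pm a'$ are strictly nested.

By Speh's criterion [M], a product of essentially discrete series and characters is irreducible if any two factors have strictly nested or mutually non-integral infinitesimal characters. This proves irreducibility.

Two orderings of the form (1) differ only on pairs from distinct overlapping chains. They are therefore related by adjacent transpositions of such pairs, and each transposition preserves the isomorphism class. ∎

### 3.1. A model for the cube

For a chain of length $m$ and degree $d$, put $\mathbb F_\Delta=\mathbb C^{\lfloor d/2\rfloor}\times\mathbb R^{d\bmod2}$ and
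$$L_\Delta=GL_m(\mathbb F_\Delta)\subset M_\Delta=GL_{md}(\mathbb R).$$
Let $L=\prod L_\Delta\subset M=\prod M_\Delta$. Let $P_J\subset L$ be the standard parabolic subgroup with Levi factor $L_J=\prod_BGL_{|B|}(\mathbb F_\Delta)$. Write $K_L,K_M,K_J$ for the maximal compact subgroups of $L,M,L_J$.

For $z\in\mathfrak a_J$, let $\nu^z$ be the character $\prod_B|\det_{\mathbb R}g_B|^{z_B}$ of $L_J$. For a character $\chi$ of $L$, define by normalized induction
$$Y_J(z)={\rm Ind}_{P_J}^L(\chi\,\delta_{P_J}^{1/2}\nu^z).$$
Let $Y_J$ be the corresponding $R_J$-module of germs. Restriction to $\mathfrak a_{J'}$ and integration over $P_J\backslash P_{J'}$ give a commutative cube of surjections $Y_J\to Y_{J'}$.

We use three facts. In them $\mathcal R^i$ denotes cohomological induction from a $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l+\mathfrak u$ of $\mathfrak m$, and $s=\dim(\mathfrak u\cap\mathfrak k)$.

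**(R1)** Standard modules can be constructed by either real or cohomological induction [V, §6.6; KV, Chapter XI]. Here this gives $\mathfrak q$ and $\chi$ such that, for small $z$,
$$\mathcal R^sY_\emptyset(z)\cong\boxtimes_\Delta\ \mathop{\times}_{\sigma\in\Delta\text{ decreasing}}\sigma_\infty\nu^{z_\sigma}.$$
On $L_\Delta$, the character $\chi\nu^{-e(\Delta)}$ is unitary. The infinitesimal character is in the good range, since the intervals $[\Delta]+a$, $a\in S_\Delta$, are disjoint.

**(R2)** In the good range, $\mathcal R^i=0$ for $i\ne s$. The functor $\mathcal R^s$ is exact, preserves irreducibility, and commutes with Hermitian duals [KV, Chapters V, VI, VIII].

**(R3)** A standard module of $GL_n(\mathbb R)$ with weakly decreasing exponents has a unique irreducible quotient. It is generated by its lowest $K$-type, which has multiplicity one [V]. Parabolic induction of a very general unramified twist of an irreducible representation is irreducible [SV].

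Put $\Phi={\rm Ind}_M^{GL_n(\mathbb R)}\circ\mathcal R^s$ and $X_J=\Phi(Y_J)$.

The compact central torus of $L$ acts on $Y_J$ by a character. So each $K_M$-multiplicity space of $\mathcal R^*Y_J$ is computed by a bounded complex of finite free modules, with differentials polynomial in $z$. By (R2), its fibres over a fixed ball around $0$ have cohomology only in degree $s$. Therefore $\mathcal R^iY_J=0$ for $i\neq s$, the $K$-multiplicity spaces of $X_J$ are finite free over $R_J$, and the fibres of $X_J$ are $X_J(z)=\Phi(Y_J(z))$.

Let $I_{J,\infty}$ be the archimedean factor of $I_J$, and $\mu$ the lowest $K$-type of $I_{\emptyset,\infty}(0)$.

**Lemma 5.** *There is an $R_J$-linear isomorphism $X_J\cong I_{J,\infty}$. Both modules are generated by their $\mu$-components, which have multiplicity one over $R_J$.*

*Proof.* By (E1), (R1) and Lemma 4, both $X_J(0)$ and $I_{J,\infty}(0)$ are nonzero quotients of $I_{\emptyset,\infty}(0)$. The second assertion follows from (R3) and Nakayama's lemma.

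Take a very general small $z\in\mathfrak a_J$. Then $\mathcal R^sY_J(z)$ and $\boxtimes_\Delta\times_{B\subset\Delta}\Pi_{B,\infty}\nu^{z_B}$ are irreducible quotients of the same standard module, so they are isomorphic. Thus $X_J(z)$ and $I_{J,\infty}(z)$ are products of the same factors. They are irreducible by (R3), and hence isomorphic.

Choose generators $f,f'$ of ${\rm Hom}_K(\mu,X_J)$ and ${\rm Hom}_K(\mu,I_{J,\infty})$. Let $Z\subset X_J\oplus I_{J,\infty}$ be the submodule generated by the image of $(f,f')$. It surjects onto both summands.

An element of ${\rm Hom}_K(\mu,U(\mathfrak g)\otimes\mu)$ multiplies $f$ and $f'$ by functions of $z$. These functions agree at very general points, so they are equal. Hence ${\rm Hom}_K(\mu,Z)=R_J(f,f')$.

The kernel of either projection of $Z$ is therefore a submodule of the other summand that does not contain $\mu$. A nonzero element of it would be nonzero in some irreducible fibre and would generate $\mu$ there. This is impossible, so both projections are isomorphisms. ∎

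### 3.2. Cohomology of the model

Write $\simeq$ for a chain of quasi-isomorphisms.

**Lemma 6.** *There are an integer $a$ and a character $\eta'$ of $\pi_0(L)$ such that*
$$C^*(\mathfrak g,K;\Phi(Y)\otimes V)\simeq C^{*-a}(\mathfrak l,K_L;Y\otimes\chi^{-1}\eta').$$
*This holds for $Y=Y_J$, and for $Y$ of finite length with the infinitesimal character of $\chi$. The chain consists of natural transformations of additive functors of $Y$. In particular, it is $R_J$-linear and compatible with the cube.*

*Proof.* Up to a character twist, each of the two inductions in $\Phi$ is the only nonzero derived functor of the right adjoint $\Psi$ to a restriction. The restriction is from a reductive pair $(\mathfrak h,K_H)$ to a parabolic pair $(\mathfrak h'+\mathfrak n,K')$.

Let $N\to\mathcal J^\bullet$ be the standard functorial injective resolution of the inducing module. For finite-dimensional $W$ we have a quasi-isomorphism
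$$C^*(\mathfrak h'+\mathfrak n,K';N\otimes W)=(\Psi\mathcal J^\bullet\otimes W)^{\mathfrak h,K_H}\longrightarrow {\rm Tot}\,C^*(\mathfrak h,K_H;\Psi\mathcal J^\bullet\otimes W).$$
Canonical truncations connect $\Psi\mathcal J^\bullet$ to its only cohomology module.

The left side equals $C^*(\mathfrak h',K';N\otimes C^*(\mathfrak n,W))$. The complex $C^*(\mathfrak n,W)$ consists of semisimple modules, so it is homotopy equivalent to its cohomology.

By Kostant's theorem, exactly one irreducible summand of this cohomology has infinitesimal character dual to that of $N$ at $z=0$. The other summands give acyclic complexes, by Wigner's and Nakayama's lemmas.

Apply this to both inductions. Including the twists, the last surviving summand has the infinitesimal character of $\chi^{-1}$. It is therefore a character $\chi^{-1}\eta'$ as stated. ∎

**Proposition 7.** *The cube $C^*(\mathfrak g,K;X_J\otimes V)$ is connected to the cube $(\Omega_J^\vee,{\rm res}^\vee)$ by maps of cubes that are $R_J$-linear quasi-isomorphisms at each vertex. Here $R_J$ acts on $\Omega_J^\vee$ by evaluation at $0$, and $(\Omega_J^j)^\vee$ is placed in degree $q_\Sigma+r-j$.*

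*Proof.* **Reduction to $L_J$.** Let $\eta$ be $\eta'$ times the orientation character of $\mathfrak l/\mathfrak k_L$. Poincaré duality and the transpose of Shapiro's isomorphism [BW, III.2.5] identify the right side of Lemma 6 with the homology complex
$$C_{D-*}(\mathfrak p_J,K_J;\nu^z\eta).$$
Here $D$ is independent of $J$, and $\nu^z$ denotes $R_J$ with that action. The maps of the cube become those induced by $\mathfrak p_J\subset\mathfrak p_{J'}$ and $R_J\to R_{J'}$.

The inclusion of $C_*(\mathfrak l_J,K_J;\nu^z\eta)$ is a map of cubes. It is a quasi-isomorphism because a central element of $\mathfrak l_J$ acts invertibly on $\bigwedge^i\mathfrak n_J\otimes\nu^z$ for $i>0$, where $\mathfrak n_J$ is the nilradical of $\mathfrak p_J$.

**Invariant forms.** Let $\omega$ be the tautological matrix-valued one-form on Hermitian, or real symmetric, $b\times b$ matrices. The invariant alternating forms are classical: they are the cohomology of the compact dual.

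* For $U(b)$, they form the exterior algebra on ${\rm tr}\,\omega^{2i-1}$, $1\le i\le b$.
* For $O(b)$, the same holds with $i$ odd.
* The sign-isotypic forms for $O(b)$ vanish for odd $b$. For even $b$ they are free of rank one over the invariants, generated by ${\rm Pf}(\omega^2)$.

The traces with $i>b$ vanish. On block-diagonal matrices, traces add and Pfaffians multiply.

Let $\mathfrak z_J\subset\mathfrak l_J$ be spanned by the elements that are real scalars on each block. The Pfaffians and the traces of degree greater than one descend to $\mathfrak l_J/\mathfrak z_J$. In degree one, the forms that descend are spanned by differences of traces on the factors of $\mathbb F_\Delta$ within a block.

So the $\eta$-isotypic forms on $\mathfrak l_J/(\mathfrak k_J+\mathfrak z_J)$ are exactly $\Omega_J$, formed with the signs $\eta_\Delta$. Restriction from $\mathfrak l_{J'}$ to $\mathfrak l_J$ preserves these spaces and equals res.

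Evaluating at $z=0$ and pairing with forms therefore gives a map of cubes
$$C_*(\mathfrak l_J,K_J;\nu^z\eta)\longrightarrow\Omega_J^\vee .\tag{2}$$
The algebra $\mathfrak z_J$ is a central direct factor of $\mathfrak l_J$, dual to $\mathfrak a_J$. Hence the source of (2) is $\Omega_J^\vee$ tensored with the Koszul resolution of $\mathbb C$ over $R_J$. So (2) is a quasi-isomorphism.

**Signs.** If $d$ is even, $L_\Delta$ is connected and $\eta_\Delta=+$. Let $d$ be odd. Apply the computation above to $M_\Delta$, with $J=\emptyset$. Since $\Omega_1^-=0$, we have $\eta_\Delta=+$ exactly when $\times_{\sigma\in\Delta}\sigma_\infty$ has nonzero cohomology with coefficients in its Kostant summand.

By [BW, III.3.3], this happens exactly when $-1\in GL_d(\mathbb R)$ acts trivially on each $\sigma_\infty\otimes W_\sigma$. Here $W_\sigma$ is the corresponding factor of the Kostant summand for $\prod GL_{d_\sigma}$. If $\sigma$ occupies places $p+1,\dots,p+d$, scalars act on $W_\sigma$ by the power
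$$-d\big(e(\sigma)+(n-d)/2-p\big).$$
Chains of odd degree do not overlap, so $p\equiv p(\sigma)\pmod2$. Thus $\eta_\Delta=\varepsilon_\Delta$.

**Degree.** The integer $D$ is unchanged when the archimedean components in a chain are twisted by the sign character. To compute it, we may therefore assume $\eta=1$. Then $D$ is the top degree of $H^*(\mathfrak g,K;I_{\emptyset,\infty}\otimes V)$.

By Shapiro's isomorphism and Kostant's theorem, this degree is a sum of three terms: the Kostant length, the top degrees $\lfloor(d_\sigma+1)^2/4\rfloor-1$ of the tempered factors [BW, III.5.1], and the degree $r$ of the Koszul cohomology of $R$. The Kostant length is the second sum in $q_\Sigma$. So $D=q_\Sigma+r$. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Put $F_J={\rm Hom}_K(\mu,I_J)$. By Lemma 5, it is a free $R_J$-module whose fibre at $0$ is isomorphic to $\mathcal I_J$. The maps $\rho_{J,J'}$ induce maps $F_J\to F_{J'}$. We define $r_{J,J'}$ to be their values at $0$.

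Choose compatible generators of the modules ${\rm Hom}_K(\mu,X_J)$. Lemma 5 then gives $I_J=X_J\otimes_{R_J}F_J$. This identification respects the maps of the cube, since a map out of $I_J$ is determined by its effect on the $\mu$-component.

Tensor the quasi-isomorphisms of Proposition 7 with the free modules $F_J$, and apply Proposition 3. ∎

**Proof of Theorem B(1).** The $GL_n(\hat{\mathbb Z})$-invariants of $F_J$ vanish if some $\sigma$ is ramified. Otherwise they are free of rank one, and $\rho_{\emptyset,J}$ acts on them by a scalar $c_J\in R_J$.

By the functional equation, $\rho_{\emptyset,J}$ is the intertwining operator to the ordering (1), followed by the surjection onto $\times_B\Pi_B\nu^{z_B}$. The surjection contributes a unit. The intertwining operator is a product of exchanges of pairs $\sigma,\tau$ from distinct overlapping chains, with $e(\sigma)\ge e(\tau)$.

If $e(\sigma)=e(\tau)$, the exchange is unitary at $0$ and contributes a unit.

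If $e(\sigma)>e(\tau)$, the archimedean integral converges and is nonzero, because $\sigma^u_\infty$ and $\tau^u_\infty$ are tempered. By Lemma 4 it is invertible. The finite places contribute, by the Gindikin–Karpelevich formula,
$$\frac{L(s,\sigma^u\times\tilde\tau^u)}{L(s+1,\sigma^u\times\tilde\tau^u)},\qquad s=e(\sigma)-e(\tau)+z_\sigma-z_\tau .$$
At $z=0$ we have $s\in\frac12\mathbb Z_{>0}$. Neither $L$-function has a pole there, since $(\sigma,\tau)$ is not a link [MW1, Appendix]. There are no zeros with real part at least $1$ [Sh]. So the ratio is a unit unless $s=\frac12$ at $z=0$.

Let $o(\Delta,\Delta')$ be the order of the central zero. It depends only on the two chains, and is symmetric by complex conjugation. We have shown that
$$c_J=\text{unit}\cdot\prod(z_\sigma-z_\tau)^{o(\Delta,\Delta')},\tag{3}$$
where the product is over pairs with $e(\sigma)=e(\tau)+\frac12$ such that the block of $\tau$ precedes the block of $\sigma$.

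We count these pairs. For $A$ before $B$, let $N(k)$ be the number of $(a,b)\in A\times B$ with $e(a)-e(b)=k$. On its coset of $\mathbb Z$, the function $N$ is unimodal, is symmetric about $e(A)-e(B)\ge0$, and changes by at most $1$ at each step. Hence $N(\frac12)-N(-\frac12)\in\{0,1\}$. The number of pairs in (3) coming from $A,B$ is therefore
$$N(-\tfrac12)=\big\lfloor\big(N(\tfrac12)+N(-\tfrac12)\big)/2\big\rfloor .$$

Let $v_{\Delta,\Delta'}(J)$ be the sum of these numbers over the pairs with one block in $\Delta$ and one in $\Delta'$. It is nondecreasing in $J$, because the floor function is superadditive. Also $v$ is the sum of those $v_{\Delta,\Delta'}$ for which $o(\Delta,\Delta')>0$.

Substitute $z=t\zeta$, for a generic $\zeta\in\mathfrak a_{\mathcal L}$. Then $c_J$ has order $\sum o(\Delta,\Delta')v_{\Delta,\Delta'}(J)$ in $t$. Call its leading coefficient $\gamma_J$.

The cube commutes, so $r_{J,J'}$ is the value of $c_{J'}/c_J$ at $t=0$. By monotonicity, this is $\gamma_{J'}/\gamma_J$ if $v(J)=v(J')$, and zero otherwise. Rescaling the basis vectors by the $\gamma_J$ proves the assertion. ∎

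**Proof of Theorem B(2).** For each chain, ${\rm res}^\vee$ makes $\mathcal B=\mathbb C\oplus\bigoplus_{b\ge1}(\Omega^\varepsilon_b)^\vee$ an associative algebra with Hilbert series $W$. When $v=0$, our complex is the tensor product over the chains of the weight $|\Delta|$ parts of their bar complexes. A tensor with $i$ factors and internal degree $j$ contributes $|\Delta|-i-j$ to $q-q_\Sigma$. So we must compute ${\rm Tor}^{\mathcal B}(\mathbb C,\mathbb C)$.

Let $y\in\mathcal B$ be dual to $1\in\Omega_1^+$, or to ${\rm pf}_2\in\Omega_2^-$. It is a central non-zero-divisor, and $\mathbb C[y]$ is a quotient algebra of $\mathcal B$.

A product of elements of positive weights $a,b$ involves only generators present in weight $\max(a,b)$. It is therefore divisible by $y$. Thus $\bar{\mathcal B}=\mathcal B/y\mathcal B$ has square-zero augmentation ideal, with Hilbert series $(1-y)W-1$. The bar complex of $\bar{\mathcal B}$ has zero differential, so its Tor series is $1/\big(1-u((1-y)W-1)\big)$.

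Resolving $\mathbb C$ by $\mathbb C[y]\xrightarrow{y}\mathbb C[y]$ gives $\bar{\mathcal B}\otimes^{\bf L}_{\mathcal B}\mathbb C\simeq\mathbb C\oplus\mathbb Cy[1]$ as complexes of $\bar{\mathcal B}$-modules. Change of rings therefore multiplies the Tor series by $1+uy$. ∎

## 5. Proof of Theorem C

By [BG, MW1], the space of square-integrable harmonic forms is
$$\mathcal H=\bigoplus_{\Sigma\text{ a chain}}\Pi_{\Sigma,f}\otimes H^*(\mathfrak g,K;\Pi_{\Sigma,\infty}\otimes V).$$
Let $j:\mathcal H\to H^*(V)$ be the natural map. Let $j'$ be its analogue for the Poincaré dual coefficient system $V^\vee\otimes\det^{n-1}$. Both respect supports.

A closed compactly supported form is cohomologous to its harmonic projection. At each level, this projection $H_c^*\to\mathcal H$ is the transpose of $j'$. Hence
$$H_!^*(V)=j\big((\ker j')^\perp\big).$$
In particular, only single chains contribute. Fix one, and put $\Pi=\Pi_\Sigma$.

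**The kernel of $j$.** In Proposition 3, the inclusion $\Pi\subset\mathcal A_\Sigma$ corresponds to the inclusion of the last vertex $J=\mathcal L$. For a single chain no blocks are reordered, so all $r_{J,J'}$ are surjective. The proof of Theorem A gives
$$\ker j=\Pi_f\otimes\sum_{J\ne\mathcal L}{\rm im}\big(\Omega_J^\vee\to(\Omega^\varepsilon_m)^\vee\big)=\Pi_f\otimes(U^\varepsilon)^\perp .\tag{4}$$
The map (2) factors through the fibre at $0$. Applying Lemma 6 to $Y_J(0)$, we can therefore also write
$$\ker j=\Pi_f\otimes\sum_{J\neq\mathcal L}{\rm im}\big(H^*(\mathfrak g,K;X_J(0)\otimes V)\to H^*(\mathfrak g,K;\Pi_\infty\otimes V)\big).\tag{5}$$

**The annihilator of $\ker j'$.** Apply (5) to $j'$. By Lemma 5, the modules occurring there are the complex conjugates of the $X_J(0)$. Poincaré duality for $(\mathfrak g,K)$-cohomology then identifies $(\ker j')^\perp$ with $\Pi_f$ tensored with the common kernel of the maps
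$$H^*(\mathfrak g,K;\Pi_\infty\otimes V)\to H^*(\mathfrak g,K;X_J(0)^h\otimes V),\qquad J\ne\mathcal L.\tag{6}$$
Here $h$ denotes the Hermitian dual.

By (R2), $X_J(0)^h=\Phi(Y_J(0)^h)$. Since $\chi$ is unitary on $|\det|=1$, the module $Y_J(0)^h$ is $\chi$ times the space of $K_L$-finite functions on $P_J\backslash L$.

The embedding of $\Pi_\infty=\Phi(\chi)$ in $X_J(0)^h$ is unique up to a scalar, because $\mu$ has multiplicity one. It is therefore induced by the inclusion of the constant functions. By Lemma 6 and Shapiro's isomorphism, (6) is restriction of forms:
$$\Omega_m^{\varepsilon'}=H^*(\mathfrak l,K_L;\eta')\longrightarrow H^*(\mathfrak p_J,K_J;\eta')=H^*(\mathfrak l_J,K_J;\eta').$$
The sign is $\varepsilon'$ because $O(m)$ acts on the orientation of the symmetric matrices by $\det^{m-1}$. The common kernel is $U^{\varepsilon'}$.

**Conclusion.** The identification $\Omega_m^{\varepsilon'}\cong(\Omega_m^\varepsilon)^\vee$ in Proposition 7 is given by the wedge product. By (4),
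$$H^*_!(V)_\Sigma\cong\Pi_f\otimes{\rm im}\big(U^{\varepsilon'}\to(U^\varepsilon)^\vee\big).$$
A monomial pairs nontrivially only with its complement. This gives the stated count.

Finally, suppose $m\ge2$ and $d\le2$. If $\varepsilon\ne\varepsilon'$, then $g_m=0$ and $U^+=0$. If both signs are $-$, then $m$ is odd and $\Omega_m^-=0$. If both are $+$, the single generator of degree $2m-1$ cannot occur in both a monomial and its complement. So the count is zero. For $n\le5$ or $n$ prime, every chain with $m\ge2$ and $md=n$ has $d\le2$. ∎

The restriction on $n$ is needed. For $d=3$, $m=2$ and $\varepsilon=+$, we have $q_\Sigma=12$, and the theorem gives interior non-cuspidal classes in degrees $9$ and $10$. Symmetric squares of level-one eigenforms thus give such classes for $GL_6(\mathbb Z)$.

## 6. The case n = 4

Let $s_{kl}=\dim S_{\ell_k-\ell_l+1}(SL_2(\mathbb Z))$. Let $a_{ijk}$ be the number of level-one cuspidal representations of $GL_3$ with infinitesimal character $\{\ell_i,\ell_j,\ell_k\}$. Let $Z$ be the number of normalized cuspidal eigenforms of level one and weight $\ell_1-\ell_4+1$ whose central $L$-value vanishes. Below, a bracket is $1$ if its condition holds and $0$ otherwise, and congruences are modulo $2$.

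**Corollary D.** *For every $\lambda$, the polynomial $\sum_q\dim H^q_{\rm Eis}(GL_4(\mathbb Z),V)\,t^q$ is the sum of the following terms.*

1. $s_{12}s_{34}t^6+s_{13}s_{24}t^5+s_{14}s_{23}t^4+s_{13}(t^3-t^5)[\lambda_1=\lambda_2,\ \lambda_3=\lambda_4]$.
2. $(t^5+t^6)\big(a_{123}[\lambda_2\equiv\lambda_4\equiv1]+a_{234}[\lambda_1\equiv\lambda_3\equiv1]\big)$.
3. $(t^4+t^5)\big(a_{124}[\lambda_2\equiv1,\ \lambda_3\equiv0]+a_{134}[\lambda_2\equiv0,\ \lambda_3\equiv1]\big)$.
4. *For each of the six pairs $i<j$, with complementary pair $k<l$:*
$$s_{kl}\,t^{7+k-l}[\ell_i-\ell_j>1,\ \lambda_i\equiv i,\ \lambda_j\not\equiv j]+s_{kl}\,t^{6+k-l}[\ell_i-\ell_j=1,\ \lambda_i\not\equiv i].$$
5. $Z(t^4+t^5)[\lambda_2=\lambda_3\equiv0,\ \lambda_1+\lambda_4=2\lambda_2]$.
6. *The product of $t^6$ with one factor for each maximal run of equal $\lambda_i$:*

| length of the run | 1 | 2 | 3 | 4 |
|---|---|---|---|---|
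| odd value | $1$ | $0$ | $t^{-3}$ | $t^{-3}$ |
| even value | $0$ | $t^{-1}$ | $0$ | $t^{-6}$ |

*Proof.* By Theorem C, we sum Theorem B over the supports with at least two members.

*Type $(2,2)$.* The partitions $12|34$, $13|24$, $14|23$ have $q_\Sigma=6,5,4$. A link requires the middle partition, $\lambda_1=\lambda_2$, $\lambda_3=\lambda_4$, and the same eigenform twice. Then only the degree-three generator of $\Omega_2^+$ survives, giving $q=3$. This is term 1.

*Type $(3,1)$.* The triples $123$ and $234$ have $q_\Sigma=6$. The other two have $q_\Sigma=5$. When both signs are $+$, the space $\Omega_\emptyset$ is a line in each of degrees $0$ and $1$. The sign formula gives terms 2 and 3.

*Type $(2,1,1)$.* Here $q_\Sigma=7+k-l$, and the two characters have signs $(-1)^{\lambda_i+i}$ and $(-1)^{\lambda_j+j+1}$.

* Unlinked characters give one class in degree $q_\Sigma$ when both signs are $+$.
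* A link of sign $-$ gives one class in degree $q_\Sigma-1$.
* A link of sign $+$ gives a map of lines from degree $q_\Sigma$ to degree $q_\Sigma+1$. It is zero exactly when the exponent of the cusp form is midway between those of the characters and its central value vanishes.

These are terms 4 and 5.

*Type $(1,1,1,1)$.* Here $q_\Sigma=6$, the chains are the runs, and their signs are $(-1)^{\lambda_i+1}$. Theorem B(2) gives term 6. ∎

For example, $\lambda=(k-3,1,1,1)$ with $k\ge4$ even gives $(1+\dim S_k)t^3$, in agreement with [Ho1].

For $\lambda=(a,0,0,-a)$ we get $\dim H^4_{\rm Eis}=Z$. This Betti number counts the level-one eigenforms of weight $2a+4$ with vanishing central value. It equals $1$ for $a=7$.

The last result is Conjecture 1 of [AGM]. Let $\Gamma_0^{(n)}(p)\subset SL_n(\mathbb Z)$ consist of the matrices with last row $(0,\dots,0,*)$ modulo $p$.

**Corollary E.** *For $p$ prime, $H^5_{\rm Eis}(\Gamma_0^{(4)}(p),\mathbb C)$ has a basis consisting of:*

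* *two classes for each newform of weight $2$ on $\Gamma_0^{(2)}(p)$;*
* *two classes for each member of an eigenbasis of $H^3_{\rm cusp}(\Gamma_0^{(3)}(p),\mathbb C)$;*
* *one class for each newform of weight $4$ on $\Gamma_0^{(2)}(p)$ with vanishing central value.*

*Proof.* Let $K_0\subset GL_4(\hat{\mathbb Z})$ be defined by the same congruence. By Theorem C, we must take $K_0$-invariants in Theorem A, for $\lambda=(0,0,0,0)$ and $(1,1,1,1)$, over the supports with at least two members.

The orbits of a parabolic subgroup on $\mathbb P^3(\mathbb F_p)$ give, for finite parts,
$$(\pi_1\times\dots\times\pi_k)^{K_0}=\bigoplus_i\pi_i^{K_0}\otimes\bigotimes_{j\ne i}\pi_j^{\rm sph}.$$
So all characters in a contributing support are unramified, and at most one member is ramified.

There are no level-one cusp forms of weight at most $4$, and $H^*_{\rm cusp}(SL_3(\mathbb Z),\mathbb C)=0$ [So]. Hence a contributing support either consists of four characters, or has exactly one member of degree greater than one. In the latter case, that member has conductor $p$ and unramified central character, and every $\mathcal I_J^{K_0}$ is a line.

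For these latter supports, the proof of Theorem B(1) applies once we check the exchanges at $p$. The only exchange is between a weight-four form and a character. Up to a common twist, it acts on the product of $\nu^{\pm1/2}$ and an unramified quadratic twist of the Steinberg representation, in dominant order. This product is irreducible, because the two Zelevinsky segments are not linked [Z]. The convergent intertwining integral is therefore invertible.

Thus terms 2–5 of Corollary D apply, now counting forms of level $p$. Forms of weight $3$ do not occur. In degree $5$, term 2 gives the classes from $GL_3$, term 4 gives those of weight $2$, and term 5 gives those of weight $4$.

It remains to treat the chain of four characters, for which $q_\Sigma=6$. For sign $+$, the complex has no term in degree $5$. For sign $-$, its only term in degree $5$ is dual to ${\rm pf}_4$. This is a boundary, since ${\rm res}({\rm pf}_4)={\rm pf}_2\otimes{\rm pf}_2$ and the maps $r_{J,\mathcal L}$ are surjective. ∎
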